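\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
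\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Optimal rates of convergence for Cardy's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal rate in the Cardy--Smirnov formula for critical site percolation on the triangular lattice of mesh $\delta$. In a piecewise smooth domain without cusps the error is $O(\delta)$, $O(\delta\log(1/\delta))$ or $O(\delta^{\pi/\theta})$, according to whether the largest angle $\theta$ at a marked point is less than, equal to or greater than $\pi$. In an arbitrary bounded simply connected domain it is $O(\delta^{1/2})$. The previous bounds were $\delta^{2/3-\eps}$ for rectangles, $\delta^{1/3-\eps}$ for smooth domains, and an unspecified power of $\delta$ in general.
\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded simply connected domain $\Omega\subset\bbC$ with four marked boundary points (or prime ends) $x_1,\dots,x_4$ in counterclockwise order. Tile the plane by regular hexagons whose centers form a triangular lattice of mesh $\delta$, and color the hexagons yellow or blue by independent fair coin tosses. Approximate $\Omega$ by a union of hexagons $\Omega^\delta$, and let $P(\Omega^\delta)$ be the probability that a yellow path in $\Omega^\delta$ joins the sides that correspond to $[x_1,x_2]$ and $[x_3,x_4]$. Smirnov \cite{Smirnov} proved that $P(\Omega^\delta)$ tends to the conformal invariant $\Pi(\Omega)$ predicted by Cardy \cite{Cardy}. Our first theorem gives the size of the error. In it, \emph{admissible} means that each side of $\Omega^\delta$ lies within $O(\delta)$ of the corresponding side of $\Omega$; see Section~\ref{sec:setup} for the precise definitions.

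\begin{theorem}\label{thm:smooth}
Let $\Omega$ be a four-pointed Jordan domain whose boundary consists of finitely many $C^{1,\alpha}$ arcs, with interior angles in $(0,2\pi]$. Let $\theta$ be the largest among the angles at the four marked points and the halves of the angles at the other corners. For every admissible discretization,
\[
P(\Omega^\delta)-\Pi(\Omega)=
\begin{cases}
O(\delta)&\text{if }\theta<\pi,\\
O(\delta\log(1/\delta))&\text{if }\theta=\pi,\\
O(\delta^{\pi/\theta})&\text{if }\theta>\pi.
\end{cases}
\]
\end{theorem}

This improves the main theorem of Mendelson, Nachmias and Watson \cite{MNW}. For piecewise analytic domains they obtained $O(\delta^c)$ for every $c<\min_{i,j}(\frac23,\frac1{6\alpha_i},\frac1{2\beta_j})$, where $2\pi\alpha_i$ are the angles at three of the marked points and $2\pi\beta_j$ are the remaining angles. Thus the bound for a rectangle goes from $\delta^{2/3-\eps}$ to $\delta$, and the bound for a disk from $\delta^{1/3-\eps}$ to $\delta\log(1/\delta)$.

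Binder, Chayes and Lei \cite{BCL} proved a power law without any regularity assumption, with an unspecified exponent that may depend on the domain. We show that the exponent $1/2$ works for all domains. Let $z_0\in\Omega$ be the point from which the three arcs determined by $x_1,x_2,x_3$ have equal harmonic measure.

\begin{theorem}\label{thm:rough}
Let $\Omega$ be any bounded simply connected domain with four marked prime ends, let $R$ be its conformal radius at $z_0$, and let $\Omega^\delta$ be its canonical discretization. Then
\[
|P(\Omega^\delta)-\Pi(\Omega)|\le C(\delta/R)^{1/2},
\]
where $C$ depends only on a lower bound for $\min\{\Pi(\Omega),1-\Pi(\Omega)\}$. The same bound holds when $\Omega^\delta$ is an arbitrary lattice quadrilateral and $\Omega$ is its interior.
\end{theorem}

In Section~\ref{sec:sharp} we show that none of these four rates can be improved in the generality in which it is stated. For a particular domain and discretization the error can be smaller. Indeed, it vanishes for certain symmetric shapes, as noted in \cite{BCL}.

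We work with the observable of Khristoforov and Smirnov \cite{KS}, whose discrete contour integrals vanish exactly. As in \cite{MNW}, we integrate the observable against a kernel adapted to its boundary values and estimate the error by arm events. Two further ideas give the sharp rates. The first is to bound the arm probabilities near the boundary by increments of the crossing probability itself. The resulting inequality improves itself and needs no boundary regularity. The second is needed to pass the three-arm exponent $2/3$. The error in the bulk is a combination of three-arm probabilities with complex weights, and we show that it cancels down to order $\delta^{1+\eta}$ for some $\eta>0$. The proof is a compactness argument in the spirit of Avellaneda and Lin \cite{AL}, based on two further discrete holomorphic observables with six disorders. Their holomorphicity is checked by the method of \cite{KS}; see \cite{KSS} for a different extension of that method.

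Corrections of the order of the mesh size have been observed numerically for rectangles by Ziff \cite{Ziff}. Power laws with unspecified exponents are also known for the convergence of the exploration path \cite{BR}. They have led to sharp asymptotics for arm probabilities \cite{DGLZ}, which supersede the half-plane estimate of \cite{MNW}. We do not use these results.

\section{Set-up and notation}\label{sec:setup}

We write $\bbD$ for the unit disk, $\bbT$ for the unit circle, $B(x,r)$ for a closed disk, $[x,y]$ for a counterclockwise boundary arc, and $\tau=e^{2\pi i/3}$. Let $\varphi$ be the conformal map from $\bbD$ to the triangle with vertices $1,\tau,\tau^2$ that fixes these points, so that $\varphi'$ is a positive multiple of $(1-w^3)^{-2/3}$. Let $\phi:\Omega\to\bbD$ be the conformal map with $\phi(x_j)=w_j:=\tau^j$ for $j=1,2,3$, and put $w_4=\phi(x_4)$. Then $\phi(z_0)=0$, and Cardy's formula reads
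\[
\Pi(\Omega)=\Pi(w_4):=|\varphi(w_4)-1|/\sqrt3 .
\]

A \emph{lattice domain} is a finite union of closed hexagons that is homeomorphic to a closed disk. Its \emph{skeleton} $\Gamma$ is the union of the edges of these hexagons. The vertices of degree three in $\Gamma$ are \emph{branch points}, and all other points of $\Gamma$ are \emph{regular}. A \emph{lattice quadrilateral} is a lattice domain $\Omega^\delta$ with four regular boundary points $u_1,\dots,u_4$ in counterclockwise order. The number $P(\Omega^\delta)$ is the probability that its yellow hexagons connect $[u_1,u_2]$ to $[u_3,u_4]$. We let $N(y,r)$ be the set of points joined to $y$ by a path in $\Omega^\delta$ of diameter at most $r$.

For $\Omega$ as in Theorem~\ref{thm:smooth}, a family of lattice quadrilaterals $\Omega^\delta$ is an \emph{admissible discretization} if every point on each of the four sides of $\Omega^\delta$ is within $O(\delta)$ of the corresponding side of $\Omega$. If some angle equals $2\pi$, we also require $\Omega^\delta\subset\overline\Omega$ and measure distances along paths in $\overline\Omega$. This prevents the lattice from gluing together the two sides of a cusp.

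For general $\Omega$ and small $\delta/R$, the \emph{canonical discretization} is the component of $z_0$ in the union of the closed hexagons contained in $\Omega$. Its marked point $u_j$ is the first point at which the curve $\phi^{-1}(tw_j)$, $0\le t<1$, meets $\partial\Omega^\delta$, moved slightly if it is a branch point.

Theorems~\ref{thm:smooth} and~\ref{thm:rough} both follow from the next statement. One should think of $\lambda$ as the mesh size seen in the disk, and of $\ell$ as a slowly varying upper bound for it.

\begin{theorem}\label{thm:general}
There is an absolute constant $\beta\in(1,4/3]$ with the following property. Let $\Omega^\delta$ be a lattice quadrilateral, and let $\psi:\Omega^\delta\to\cD$ be continuous, and holomorphic in the interior. Let $w_4$ lie in the open arc $(w_3,w_1)$, and let $y\mapsto y^*$ be a map $\partial\Omega^\delta\to\bbT$ that sends each of the four closed sides into the corresponding closed arc. Suppose that continuous functions $\ell:\cD\to(0,1]$ and $\lambda:\bbT\to(0,\infty)$ and a constant $K$ satisfy
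\begin{enumerate}[label=(\roman*)]
\item $\ell(w)^3\le K\ell(w')\,(\ell(w')+|w-w'|)^2$ for all $w,w'\in\cD$;
\item $\lambda\le K\ell$ on $\bbT$, and $1/K\le\lambda(w')/\lambda(w)\le K$ whenever $|w-w'|\le\ell(w)$;
\item $|\psi(z)-y^*|\le Kt^\beta\min\{\lambda(y^*),\ell(\psi(z))\}$ for $y\in\partial\Omega^\delta$, $t\ge1$ and $z\in N(y,t\delta)$.
\end{enumerate}
Then, with $\varrho(w)=\min_{1\le j\le4}|w-w_j|$,
\begin{equation}\label{eq:general}
|P(\Omega^\delta)-\Pi(w_4)|\le C\sum_{j=1}^4\ell(w_j)+C\int_\bbT\frac{\lambda(w)}{\ell(w)+\varrho(w)}\,|dw|,
\end{equation}
where $C$ depends only on $K$ and on a lower bound for $\dist(w_4,\{w_1,w_3\})$.
\end{theorem}

\begin{remark}
Suppose that no angle equals $2\pi$. Moving $[x_1,x_2]$ and $[x_3,x_4]$ outward and the other two sides inward, by a large multiple of $\delta$, makes a crossing harder. The opposite move makes it easier. Both moves give admissible discretizations, so Theorem~\ref{thm:smooth} holds for every convention whose crossing event lies between these two, including that of \cite{MNW}.
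\end{remark}

\begin{remark}
Besides the identities of \cite{KS}, we use only the RSW and BK inequalities and the fact that the alternating four-arm exponent is greater than $1$.
\end{remark}

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The constants may depend on the data in the statement being proved. In Sections~\ref{sec:prelim} and~\ref{sec:error} they do not depend on the domain or the mesh, and there $\Omega$ itself denotes a lattice domain.

\section{Preliminaries}\label{sec:prelim}

We begin with the loop representation of \cite{KS}. Let $U$ be a set of regular points of even cardinality. A \emph{configuration with sources $U$} is a disjoint union of simple loops and simple arcs in $\Gamma$ such that $U$ is the set of endpoints of the arcs. We call the arcs \emph{strands}; they define a pairing of $U$. Write $\oplus$ for addition modulo~$2$. If $\xi_0$ is one configuration, then a uniformly random one is $\xi=\xi_0\oplus\partial\sigma$, where $\sigma$ is a uniformly random set of hexagons of $\Omega$. We denote its law by $\bbP_U$. The following facts are immediate.
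\begin{enumerate}[label=(L\arabic*)]
\item Adding a fixed path from a source $z$ to a regular point $z'$ is a measure-preserving bijection that moves the source to $z'$. If the path meets no branch point and no other source, the pairing is unchanged.
\item Let $\Omega'\subset\Omega$ be a lattice domain. Given the part of $\xi$ outside $\Omega'$, the part inside is uniform. Its sources are $U\cap\Omega'$ and the vertices at which $\xi$ enters $\Omega'$.
\item For a fixed path $\gamma$, the probability $\bbP_U(\gamma\subset\xi)$ is the same for all $U$ for which it is nonzero. Indeed, if $\gamma\subset\xi_0$, the event says that $\partial\sigma$ contains no segment of $\gamma$.
\item Let $z_1,z_2,z_3$ be points close to a branch point $v$, one on each edge, and let $|U|$ be odd. The configurations with sources $U\cup\{z_k\}$ are the sets $\xi\oplus[v,z_k]$, where $\xi$ has odd degree exactly on $U\cup\{v\}$. Their pairing does not depend on $k$ unless $\xi$ contains a \emph{tripod}: three otherwise disjoint paths from $v$, through $z_1,z_2,z_3$, to points $y_1,y_2,y_3\in U$. In that case $z_k$ is paired with $y_k$, and the other two $y$'s are paired with each other.
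\end{enumerate}

Fix regular boundary points $u_1,u_2,u_3$ in counterclockwise order, and put $I_1=[u_2,u_3]$, $I_2=[u_3,u_1]$, $I_3=[u_1,u_2]$. The observable of \cite{KS} is
\[
F(z)=\sum_{j=1}^3\tau^j\,\bbP_{\{u_1,u_2,u_3,z\}}(z\text{ is paired with }u_j).
\]
By (L1) it is locally constant on $\Gamma$ away from the branch points and the $u_j$.

Suppose now that $u_j$ is a source and that all other sources lie on $I_j$. Moving, adding or removing those sources amounts to adding subarcs of $I_j$. So the law of the strand from $u_j$, stopped at its first visit to $I_j$, does not depend on them. Let $\mu_j$ be the law of the point of this first visit, and let $\mu=\mu_1+\mu_2+\mu_3$.

\begin{lemma}[\cite{KS}, restated]\label{lem:KS}\
\begin{enumerate}[label=(\alph*)]
\item For each branch point $v$ there is a number $\Psi(v)$ such that $F-\Psi(v)n$ takes the same value on the three edges near $v$, where $n$ is the unit vector from $v$ along the edge. Moreover, $|\Psi(v)|$ is at most the probability of a tripod at $v$.
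\item The jump of $F$ at $y\in\partial\Omega$, in the counterclockwise direction, is $-i\sqrt3\sum_j\tau^j\mu_j(\{y\})$.
\item For a lattice quadrilateral, $P(\Omega)=\mu_2([u_3,u_4])$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (L4), because the legs of a tripod reach $u_1,u_2,u_3$ in counterclockwise order. Take indices modulo $3$. By planarity, a point $z\in I_j$ is paired with $u_{j+2}$ if the strand from $u_j$ first visits $I_j$ in $[u_{j+1},z)$, and with $u_{j+1}$ otherwise. Hence $F(z)=\tau^{j+1}+(\tau^{j+2}-\tau^{j+1})\mu_j([u_{j+1},z))$, which gives (b). Finally, $P(\Omega)$ is the probability that $u_4$ is paired with $u_1$, which gives (c).
\end{proof}

\subsection{Percolation estimates}

Let $\Lambda_r(x)$ be the lattice domain formed by the hexagons that meet $B(x,r)$. For some $c>0$ and all $\delta\le s<t$, the annulus $\Lambda_t(x)\setminus\Lambda_s(x)$ is crossed by a monochromatic path with probability $O((s/t)^c)$, and by four paths of alternating colors with probability $O((s/t)^{1+c})$. The first bound is the RSW estimate, and the second holds because the four-arm exponent is $5/4$; see \cite{SW,Werner}. We need versions of these bounds in the presence of sources.

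\begin{lemma}\label{lem:annulus}
There is $c_0\in(0,1]$ with the following property. Suppose that $\Lambda_t(x)\subset\Omega$, that $\delta\le s<t$, and that the annulus $\Lambda_t(x)\setminus\Lambda_s(x)$ contains no source. Then the number $\calC$ of disjoint crossings of the annulus by $\xi$ satisfies
\[
\bbP_U(\calC\ge2)\lesssim(s/t)^{c_0},\qquad \bbP_U(\calC\ge4)\lesssim(s/t)^{1+c_0}.
\]
\end{lemma}

\begin{proof}
We may assume $t\ge10s$. Consider only the edges shared by two hexagons of the annulus. The law of $\xi$ on these edges depends only on the parity of $|U\cap\Lambda_s(x)|$, which is also the parity of $\calC$. In the even case we may take $\xi=\partial\sigma$. Then $\calC$ has a uniformly exponential tail by RSW and BK. By H\"older's inequality, for small $c_0$, the two asserted bounds hold even for $\bbE_{\rm even}[\calC\one_{\calC\ge k}]$ with $k=2,4$.

In the odd case we switch colors, as in \cite{ADA}. Fix a crossing path $\gamma$, write $\xi=\gamma\oplus\partial\sigma$, and let $\sigma_\gamma$ be the set of hexagons that border $\gamma$ on its right. Suppose that $\gamma\subset\xi$ and $\calC\ge k+1$. Then $\sigma_\gamma$ lies between $\gamma$ and the next crossing to the right. Therefore $\partial(\sigma\oplus\sigma_\gamma)$ contains $\gamma$ and all other crossings of $\xi$, except possibly that next one. Since $\sigma\mapsto\sigma\oplus\sigma_\gamma$ preserves the measure,
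\[
\bbP_{\rm odd}(\calC\ge k+1)\le\sum_\gamma\bbP_{\rm even}(\gamma\subset\xi,\ \calC\ge k)=\bbE_{\rm even}[\calC\one_{\calC\ge k}].\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $x\in\partial\Omega$ and $\delta\le s<t$. Let $E\subset\Omega\cap B(x,s)$ and $E'\subset\Omega\setminus B(x,t)$ be compact and path connected. If $|U|\le6$, then $\xi$ contains two disjoint paths from $E$ to $E'$ with probability $O((s/t)^c)$, for an absolute $c>0$.
\end{lemma}

\begin{proof}
Two such paths, together with arcs in $E$ and $E'$, form a Jordan curve whose inside lies in $\Omega$. The hexagons along the inner side of the first path form a chain in $\Omega$ in which no two consecutive hexagons are separated by $\xi$. This chain crosses some fixed annulus about $x$ that contains no source and has ratio of radii $\gtrsim(t/s)^{1/7}$.

A cycle of hexagons of $\Omega$ in that annulus cannot surround the boundary point $x$. So it surrounds no source, and it crosses $\xi_0$ an even number of times. Hence $\xi_0=\partial\sigma_0$, for some $\sigma_0$, on the edges between hexagons of $\Omega$ in the annulus. Our chain is then monochromatic for the uniform coloring $\sigma\oplus\sigma_0$, and RSW applies.
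\end{proof}

The next lemma takes the place of all boundary arm exponents.

\begin{lemma}\label{lem:hitting}
Let $S\subset\Omega$ be a connected union of hexagons, of diameter at most $r$, that contains an edge of $\partial\Omega$. Let $U$ consist of $u_1,u_2,u_3$ and an odd number of points of $S$. Then for $v\in S$,
\[
\bbP_U(\text{the strands from }u_1,u_2,u_3\text{ all meet }S)\le2\mu(N(v,Cr)).
\]
\end{lemma}

\begin{proof}
Choose an unmarked regular point $x\in S\cap\partial\Omega$, say $x\in I_1$. On the event in question, stop the three strands at their first visits to $S$, and let $\gamma$ be the one from $u_1$. The other two, together with $S$, connect $u_2$ to $u_3$. So $\gamma$ can meet $I_1$ only at its last point.

Now take the sources to be $\{u_1,x\}$. The path $\gamma$ can be continued to $x$ by a path $\gamma'\subset S$, so by (L3) it has the same probability as before. Given $\gamma\subset\xi$, we have $\xi=\gamma\oplus\gamma'\oplus\partial\sigma$, where $\sigma$ is a uniform subset of the hexagons that do not border $\gamma$. By RSW, with probability at least $1/2$ no path of $\partial\sigma$ leads from $S$ to distance $Cr/4$. In that case the rest of the strand stays in $N(v,Cr)$, and so does its first visit to $I_1$. Sum over $\gamma$.
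\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Background and set-up}

Let $J_1,J_2,J_3$ be the arcs $[w_2,w_3]$, $[w_3,w_1]$, $[w_1,w_2]$ of $\bbT$. Let $\nu^0_j$ be the probability measure $|\varphi'(w)|\,|dw|/\sqrt3$ on $J_j$, and let $\nu^0=\sum_j\nu^0_j$. On $J_j$ we have $d\varphi=-i\sqrt3\,\tau^j\,d\nu^0_j$, that is,
\begin{equation}\label{eq:phase}
\tau^j=-w\,(1-w^3)^{-2/3}\,|1-w^3|^{2/3},\qquad w\in J_j .
\end{equation}
The \emph{disk algebra} consists of the continuous functions on $\cD$ that are holomorphic in $\bbD$. For $g$ in the disk algebra, Cauchy's theorem gives
\begin{equation}\label{eq:cauchy0}
\sum_j\tau^j\int g\,d\nu^0_j=0 .
\end{equation}
The measures $\mu_j$ obey an approximate form of this identity, whose proof we defer to Section~\ref{sec:error}.

\begin{lemma}\label{lem:cauchy}
Let $\eta=c_0/2$. If $G$ is continuous on a three-pointed lattice domain and holomorphic in its interior, then, with an absolute implied constant,
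\[
\Bigl|\sum_j\tau^j\int G\,d\mu_j\Bigr|\lesssim\sum_{k\ge0}2^{-k(1+\eta)}\int\osc\bigl(G;N(y,2^k\delta)\bigr)\,d\mu(y).
\]
\end{lemma}

We also recall three facts about conformal maps. First, if $\Omega$ is as in Theorem~\ref{thm:smooth} and has angle $\pi/p$ at $x\in\partial\Omega$, then near $x$
\begin{equation}\label{eq:corner}
|\phi(z)-\phi(x)|\asymp|z-x|^p,\qquad|\phi'(z)|\asymp|z-x|^{p-1};
\end{equation}
see \cite[Theorems 3.5 and 3.9]{Pom}. Second, if $f$ is univalent in $\bbD$ and $E\subset f(\bbD)$ is connected, then the Beurling estimate and Koebe's theorem (see \cite[Chapter 3]{Lawler}) give
\begin{equation}\label{eq:beurling}
\diam f^{-1}(E)\lesssim\bigl(\diam E/|f'(0)|\bigr)^{1/2}.
\end{equation}
Third, for such $f$ and $0<r<1$,
\begin{equation}\label{eq:means}
\int_\bbT|f'(rw)|^{-1}\,|dw|\lesssim|f'(0)|^{-1}(1-r)^{-2/3}.
\end{equation}
This is due to Pommerenke \cite[Chapter 8]{Pom}, and we repeat his argument to see that the constant is absolute. Let $f'(0)=1$, $u=(f')^{-1/2}=\sum a_nw^n$ and $I(t)=\sum|a_n|^2t^n$. The Kraus--Nehari bound on the Schwarzian derivative says that $|u''|\le3|u|/(1-|w|^2)^2$. Hence $t^2I^{(4)}(t)\le9(1-t)^{-4}I(t)$. The fourth derivative of $(1-t)^{-2/3}$ is $\frac{880}{81}(1-t)^{-14/3}$, and $9/t^2<\frac{880}{81}$ for $t\ge0.95$. The derivatives of $I$ at $0.95$ are bounded by the distortion theorem, so comparison gives $I(t)\lesssim(1-t)^{-2/3}$.

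\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take $\beta=1+\eta/3$, so that $\beta^2<1+\eta$. Let $\nu_j$ be the image of $\mu_j$ under $y\mapsto y^*$. It is a probability measure on $J_j$. Put $\nu=\sum_j\nu_j$, and for $g$ in the disk algebra define
\[
\calL(g)=\sum_j\tau^j\int g\,d\nu_j,\qquad
[g]_w=\sup_{w'\in\cD}|g(w)-g(w')|\Bigl(1+\frac{|w-w'|}{\min\{\lambda(w),\ell(w')\}}\Bigr)^{-\beta}.
\]
By (iii), $|g(\psi(z))-g(y^*)|\lesssim2^{k\beta^2}[g]_{y^*}$ for $z\in N(y,2^k\delta)$. Lemma~\ref{lem:cauchy} with $G=g\circ\psi$ therefore gives
\begin{equation}\label{eq:L}
|\calL(g)|\lesssim\int[g]_w\,d\nu(w).
\end{equation}
We use this inequality twice: first to bound $\nu$, and then to identify it.

\smallskip\noindent\emph{Step 1: an upper bound for $\nu$.} We claim that
\begin{equation}\label{eq:density}
\nu(B(w_0,s))\lesssim\nu^0(B(w_0,s))\qquad\text{for }w_0\in\bbT,\ s\ge\ell(w_0).
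\end{equation}
Let $L$ be a large constant. Let $A$ be the supremum of $\nu(B(w_0,s))/\nu^0(B(w_0,s))$ over $w_0\in\bbT$ and $s\ge L\ell(w_0)$; it is finite. Fix such a pair. We may assume that $s$ is less than a small absolute constant, since otherwise the ratio is bounded. Write
\[
V(t)=t\,(t+|1-w_0^3|)^{-2/3}\asymp\nu^0(B(w_0,t)),\qquad 0<t\le4 .
\]

Our test function is $g=-k(w)(1-w^3)^{2/3}/w$, so that $\tau^jg=k\,|1-w^3|^{2/3}$ on $J_j$ by \eqref{eq:phase}. If $w_0$ is at distance at least $2s$ from the cube roots of unity, take
\[
k(w)=\frac{2\bar aw}{1-\bar aw},\qquad a=(1-s)w_0 .
\]
Then $1+\Re k$ is the Poisson kernel at $a$. Otherwise we may assume by symmetry that $|w_0-1|<2s$, and we take
\[
k(w)=\frac{2w}{1-w}\Bigl(1+\frac s{1-w}\Bigr)^{-1/3},\quad\text{so that}\quad g(w)=-\frac{2(1+w+w^2)^{2/3}}{(1+s-w)^{1/3}} .
\]
For $w=e^{i\vartheta}$ and $q=\cot(\vartheta/2)$ we have $k=(iq-1)(1+s/2+isq/2)^{-1/3}$. Thus $1+\Re k\ge0$ on $\bbT$, and $1+\Re k\gtrsim|q|^{2/3}s^{-1/3}$ on $\bbT\cap B(1,3s)$. In both cases $g$ is in the disk algebra, and
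\begin{equation}\label{eq:bump}
\Re(\tau^jg)\ge c\,\one_{B(w_0,s)}/V(s)-2\qquad\text{on }J_j .
\end{equation}

Put $t=s+|w-w_0|$ and $t'=s+|w'-w_0|$. The formulas for $g$ give, on $\cD$,
\[
|g(w)|\lesssim\frac1{V(t)},\qquad |g(w)-g(w')|\lesssim\frac{(|w-w'|/t)^{2/3}}{V(t)}\quad\text{if }t'\ge t/2 .
\]
By (i), with $\ell_0=\ell(w_0)$, we have $\ell(w)/t\lesssim(\ell_0/t)^{1/3}$, and likewise for $w'$. So the points $w'$ with $t'\ge t/2$ contribute $O((\ell_0/t)^{2/9}/V(t))$ to the supremum that defines $[g]_w$. If $t'<t/2$, then $|w-w'|\ge t/2$, and the contribution is at most a constant times
\[
\Bigl(\frac{\ell(w')}t\Bigr)^\beta\frac1{V(t')}\lesssim\Bigl(\frac{\ell_0}{t'}\Bigr)^{\beta/3}\Bigl(\frac{t'}t\Bigr)^{\beta-1}\frac1{V(t)}\le\Bigl(\frac{\ell_0}t\Bigr)^{\beta-1}\frac1{V(t)} .
\]
Hence $[g]_w\lesssim(\ell_0/t)^{c_1}/V(t)$ with $c_1=\min\{2/9,\beta-1\}$. Also $\nu(B(w_0,t))\lesssim AV(t)$ for $t\ge s$. Summing over dyadic values of $t$ in \eqref{eq:L}, we get $|\calL(g)|\lesssim AL^{-c_1}$. By \eqref{eq:bump} it follows that $A\le C+CAL^{-c_1}$, with $C$ independent of $L$. For large $L$ this gives $A\le2C$. Since $\nu^0$ is doubling, \eqref{eq:density} follows.

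\smallskip\noindent\emph{Step 2: the crossing probability.} We may assume that the four numbers $\ell(w_j)$ are small. Let $g_0$ be a primitive of $\kappa(1-w^3)^{-1/3}/(w-w_4)$, where $\kappa\ne0$. By \eqref{eq:phase},
\[
\tau^j\,dg_0=-i\kappa\,|1-w^3|^{2/3}\frac{w^2}{(1-w^3)(w-w_4)}\,|dw|\qquad\text{on }J_j .
\]
The fraction has constant argument modulo $\pi$ on $\bbT$. We choose $\kappa$ so that the right side is imaginary. Write
\[
g_0=h+\kappa'\log X,\qquad X=1-w/w_4,\qquad |h'|\lesssim|1-w^3|^{-1/3}.
\]
Since $\Re(\tau^2g_0)$ is constant on each side of $w_4$, the nonzero number $\tau^2\kappa'$ is imaginary, and $\Re(\tau^2g_0)$ jumps at $w_4$. After multiplying $\kappa$ by a real number, we have $\Re(\tau^jg_0)=a_j$ on $J_j$ for $j=1,3$, and $\Re(\tau^2g_0)=a_2+\one_{[w_3,w_4)}$ on $J_2\setminus\{w_4\}$, with constants $a_j$.

Let $s=\ell(w_4)$ and $t=s+|w-w_4|$. We regularize $g_0$ by setting
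\[
g=h+\kappa'\bigl(2\log(X+s)-\log(X+2s)\bigr).
\]
Then $g-g_0=\kappa'\log\bigl(1+\frac{s^2}{X(X+2s)}\bigr)$, and so $\Re(\tau^j(g-g_0))=O(s^2/t^2)$ on $J_j$. By \eqref{eq:density}, $\int s^2t^{-2}\,d(\nu+\nu^0)\lesssim s$; in particular $\nu(\{w_4\})\lesssim s$. By Lemma~\ref{lem:KS}(c), $P(\Omega^\delta)$ lies between $\nu_2([w_3,w_4))$ and $\nu_2([w_3,w_4])$, while $\Pi(w_4)=\nu_2^0([w_3,w_4])$. Subtract \eqref{eq:cauchy0} from $\calL(g)$ and take real parts. The constants $a_j$ cancel, because $\nu_j$ and $\nu_j^0$ both have mass one, and we obtain
\begin{equation}\label{eq:PL}
P(\Omega^\delta)-\Pi(w_4)=\Re\calL(g)+O(s).
\end{equation}

Next we claim that, with $\lambda=\lambda(w)$ and $D=|1-w^3|$,
\begin{equation}\label{eq:gnorm}
[g]_w\lesssim\lambda(\lambda+D)^{-1/3}+\lambda/t .
\end{equation}
The first term bounds $[h]_w$, because $|h(w)-h(w')|\lesssim|w-w'|(|w-w'|+D)^{-1/3}$. The logarithms change by $O(|w-w'|/t)$ if $s+|w'-w_4|\ge t/2$, and such points contribute $O(\lambda/t)$. The other points contribute $O((\lambda/t)^\beta\log(2t/s))$. This is also $O(\lambda/t)$, since $\lambda/t\lesssim\ell(w)/t\lesssim(s/t)^{1/3}$ by (i) and (ii).

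Cover $\bbT$ by arcs $\bbT\cap B(w,\ell(w))$ so that no point lies in more than two of them. By (i), $\ell(w')\asymp\ell(w)$ whenever $|w-w'|\lesssim\ell(w)$. So $\ell$, $\lambda$ and $\ell+\varrho$ vary by bounded factors on each arc. The arcs whose centers satisfy $D\le10\ell$ lie in the disks $B(w_j,C\ell(w_j))$, $j\le3$. By \eqref{eq:density} and \eqref{eq:gnorm}, such a disk contributes $O(\ell(w_j)^{2/3}\ell(w_j)^{1/3})$ to $\int[g]_w\,d\nu$. Every other arc has $\nu$-mass $O(\ell D^{-2/3})$, and contributes at most a constant times
\[
\lambda\ell\,\bigl(D^{-1}+D^{-2/3}t^{-1}\bigr)\lesssim\frac{\lambda\ell}{\ell+\varrho}.
\]
Here we used $\min\{D,t\}\gtrsim\ell+\varrho$ and $\max\{D,t\}\gtrsim1$. Sum over the arcs and apply \eqref{eq:L} and \eqref{eq:PL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
We first find an entire function $T$ with $T(\Omega^\delta)\subset\overline\Omega$ and $T(z)=z+O(\delta)$ on $\Omega^\delta$. If some angle is $2\pi$, the identity will do. Otherwise there is a continuous vector field on $\partial\Omega$ that makes an acute angle with the inward normal, and with both one-sided normals at a corner. It winds once, so it has the direction of $(z_0-z)e^{i\vartheta(z)}$ for a continuous real function $\vartheta$. By Walsh's theorem \cite{Walsh}, $\vartheta$ is a uniform limit on $\partial\Omega$ of imaginary parts of polynomials. Hence some field $(z_0-z)e^{q(z)}$, with $q$ a polynomial, makes acute angles with the normals too. For large $C$ and small $\delta$, the map $T(z)=z+C\delta(z_0-z)e^{q(z)}$ sends $\partial\Omega^\delta$ into $\Omega$. By the argument principle it sends all of $\Omega^\delta$ into $\Omega$.

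Put $\psi=\phi\circ T$ and $y^*=\phi(\hat y)$, where $\hat y$ is a point within $O(\delta)$ of $y$ on the corresponding side of $\Omega$. The point $u_j$ is close to two adjacent sides, so we can take $\hat u_j=x_j$. Let $x_5,\dots,x_n$ be the unmarked corners, and let $\pi/p_i$ be the angle at $x_i$ for $1\le i\le n$. Define
\[
b_i=\frac{\min\{p_i,\beta\}-1}{p_i}\in[-1,\tfrac14],\qquad \eps_i=\delta^{1/(1-b_i)},\qquad
\ell(w)=\delta\prod_{i=1}^n\bigl(\eps_i+|w-\phi(x_i)|\bigr)^{b_i},
\]
and let $\lambda=\ell$. Note that $\eps_i\ge\delta^{p_i}$, with equality if $p_i\le1$.

We check (i), which implies (ii). Since $\delta^{3/2}\lesssim\ell\lesssim\delta^{1/2}$, it holds when $|w-w'|\gtrsim1$. It is also clear away from the points $\phi(x_i)$. Near one of these points, drop the index and write $\ell(w)\asymp\eps(X/\eps)^b$ with $X=\eps+|w-\phi(x)|$; define $X'$ in the same way from $w'$. If $X'/X\in[\frac12,2]$, there is nothing to prove. Otherwise $|w-w'|\asymp\max\{X,X'\}$. We have $\ell(w)^2\lesssim\eps X\lesssim\ell(w')X$ for $b\ge0$, and $\ell(w)^2\lesssim\eps^2\lesssim\ell(w')X'$ for $b<0$. Thus $\ell(w)^2\lesssim\ell(w')|w-w'|$, which implies (i).

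For (iii) we may assume $t\delta\lesssim1$. If $z,z'$ are joined in $\overline\Omega$ by a path of diameter $O(t\delta)$, then \eqref{eq:corner} gives
\[
|\phi(z)-\phi(z')|\lesssim t\delta\prod_i(t\delta+|z-x_i|)^{p_i-1}\lesssim t^\beta\delta\prod_i(\delta+|z-x_i|)^{p_ib_i}\lesssim t^\beta\ell(\phi(z)).
\]
In each product, all factors but one are of order one. The same bound holds with $\ell(\phi(z'))$ on the right, and (iii) follows.

It remains to evaluate \eqref{eq:general}. A marked point contributes at most a constant times
\[
\eps_j+\delta\int_{\eps_j}^1t^{b_j-1}\,dt .
\]
This is $O(\delta)$ if $p_j>1$, $O(\delta\log(1/\delta))$ if $p_j=1$, and $O(\delta^{p_j})$ if $p_j<1$. An unmarked corner contributes $O(\delta\int_0^1(\eps_i+t)^{b_i}dt)$. This is $O(\delta\log(1/\delta))$ if its angle is $2\pi$, and $O(\delta)$ otherwise. The rest of $\bbT$ contributes $O(\delta)$.
\end{proof}

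\begin{proof}[Proof of Theorem~\ref{thm:rough}]
We may assume that $R=1$ and that $\delta$ is small. Let $\psi=\phi$ and $f=\phi^{-1}$. Let $\ell$ be the constant $\delta^{1/2}$, and put
\[
\lambda_0(w)=\ell\Bigl(\frac{\ell}{|f'((1-\ell)w)|}\Bigr)^{1/2},\qquad\lambda=\lambda_0+\frac{\ell^2}{\ell+\varrho}.
\]
Condition (i) is trivial, and (ii) follows from Koebe's distortion theorem.

Let $E\subset\Omega$ be connected and of diameter $O(t\delta)$, where $t\ge1$. Suppose that $\phi(E)$ comes within $O(\ell)$ of $w\in\bbT$. We claim that
\begin{equation}\label{eq:localB}
\diam\phi(E)\lesssim t\lambda_0(w).
\end{equation}
Let $m$ be an automorphism of $\bbD$ with $m(0)=(1-\ell)w$, and let $e=\lambda_0(w)/\ell$. By \eqref{eq:beurling} for $f\circ m$, the set $m^{-1}(\phi(E))$ has diameter $O(\sqrt t\,e)$. If $\sqrt t\,e$ is less than a small constant, then $|m'|\lesssim\ell$ on its convex hull, and \eqref{eq:localB} follows. Otherwise \eqref{eq:beurling} for $f$ gives $\diam\phi(E)\lesssim\sqrt t\,\ell\lesssim te\ell$, as claimed.

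If $\Omega^\delta=\overline\Omega$, take $y^*=\phi(y)$. Then \eqref{eq:localB} gives (iii). For the canonical discretization, each $y\in\partial\Omega^\delta$ lies on a hexagon that is not contained in $\Omega$. So $y$ is joined to $\partial\Omega$, outside $\Omega^\delta$, by a path of length $O(\delta)$. By \eqref{eq:beurling} and \eqref{eq:localB}, the point $w=\phi(y)/|\phi(y)|$ satisfies $|\phi(z)-w|\lesssim t\lambda_0(w)$ for $z\in N(y,t\delta)$.

Continue the four curves that define the $u_j$ by such short paths. They cut $\Omega$ into four sectors, each containing one side of $\Omega^\delta$, and their images lie within $O(\ell)$ of the radii to the $w_j$. Hence $w$ either lies in the arc that corresponds to the side of $y$, or is within $O(\ell)$ of an endpoint $w_j$ of that arc. We set $y^*=w$ in the first case and $y^*=w_j$ in the second; for $y=u_j$ we always set $y^*=w_j$. Since $\lambda(w_j)\ge\ell$, condition (iii) holds.

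Finally we bound the integral in \eqref{eq:general}. The term $\ell^2/(\ell+\varrho)$ in $\lambda$ contributes $O(\ell)$. For $\ell\le\rho\le1$, let $m$ be an automorphism of $\bbD$ with $m(0)=(1-\rho)w_j$. By Koebe's theorem, $|(f\circ m)'(0)|\gtrsim\rho^2$. Let $Q=\{w:\ell/2\le1-|w|\le\ell,\ |w-w_j|\le4\rho\}$. On $m^{-1}(Q)$ we have $1-|\zeta|\asymp\ell/\rho$ and $|m'(\zeta)|\asymp\rho$. So \eqref{eq:means} for $f\circ m$ gives
\[
\int_Q\frac{dA}{|f'|}\asymp\rho^3\int_{m^{-1}(Q)}\frac{dA}{|(f\circ m)'|}\lesssim\ell\,(\rho/\ell)^{2/3}.
\]
By distortion, the average of $(\lambda_0/\ell)^2$ over $\bbT\cap B(w_j,2\rho)$ is therefore $O((\ell/\rho)^{1/3})$. Apply the Cauchy--Schwarz inequality and sum over $\rho=2^k\ell$:
\[
\int_\bbT\frac{\lambda_0}{\ell+\varrho}\,|dw|\lesssim\ell\sum_{k\ge0}2^{-k/6}\lesssim\ell.\qedhere
\]
\end{proof}

\section{Bounding the error term}\label{sec:error}

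This section proves Lemma~\ref{lem:cauchy}. The main task is to show that $\Psi$ takes almost the same value at the two ends of an edge. We take $\delta=1$ and put the origin at the midpoint of an edge $[v,-v]$. We write $\Lambda_r=\Lambda_r(0)$, and radii $r,R$ are powers of two that are at least $16$. The lattice and the sets $\Lambda_r$ are invariant under $z\mapsto-z$.

\subsection{Twisted three-arm probabilities}

Let $b=(b_1,b_2,b_3)$ be points close to $v$ on its three edges, in \emph{clockwise} order. Let $U$ be a set of odd cardinality of further sources, and let $\chi$ be a function of the pairings of $b\cup U$. Define
\[
\av\chi=\bbE_{b\cup U}[\chi]+\bbE_{(-b)\cup U}[\chi],
\]
where $-b_j$ plays the role of $b_j$ in the second term. Call $\chi$ \emph{twisted} if it has two properties:
\begin{itemize}
\item it vanishes whenever two of the $b_j$ are paired with each other;
\item it is multiplied by $\tau$ when the partner of each $b_j$ is handed to $b_{j+1}$.
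\end{itemize}

For $U=\{z_1,z_2,z_3\}$ we define four functions $Y,Z_1,Z_2,Z_3$. If no two $b$'s are paired, then $Y=0$, and $Z_i=\tau^j$ where $b_j$ is the partner of $z_i$. Otherwise all $Z_i$ vanish, and $Y=\tau^j$ where $b_j$ is the only $b$ that is paired with a point of $U$. The $Z_i$ are twisted, while $Y$ has only the second property. We allow two of the $z_i$ to coincide. They are then removed from the sources and regarded as paired with each other.

Let $M(r)$ be the supremum of $|\av\chi|$ in the domain $\Lambda_r$, over all $U\subset\partial\Lambda_r$ and all twisted $\chi$ with $|\chi|\le1$.

\begin{prop}\label{prop:twisted}
We have $M(r)\lesssim r^{-1-\eta}$, where $\eta=c_0/2$.
\end{prop}

We use $M$ in the following way. Suppose that $\Lambda_r\subset\Omega$ and that $U$ lies outside $\Lambda_r$. By (L1), the part of $\xi$ outside $\Lambda_r$ has the same law for $b$ and for $-b$. Let $X$ be a function of this outer part and of the pairing of the inner part. Suppose that $X$ is twisted in its second argument, and that it vanishes unless the outer part belongs to an event $\calE$. Then (L2) gives
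\begin{equation}\label{eq:cond}
|\av X|\le\|X\|_\infty\,M(r)\,\bbP(\calE).
\end{equation}

Our first step reduces the number of boundary sources to three. Let $m(r)$ be the supremum of $|\av{Z_1}|$ over all lattice domains $\Omega\supset\Lambda_r$ and all regular points $z_1,z_2,z_3\in\partial\Omega$.

\begin{lemma}\label{lem:reduce}
We have $M(R)\lesssim R^{-1-c_0}+\sum_{r<R}(r/R)^{1+c_0}m(r)$.
\end{lemma}

\begin{proof}
In $\Lambda_R$, follow the strands from all points of $U\subset\partial\Lambda_R$ until they end or first meet $\Lambda_r$. Let $\gamma_r$ be the union of these paths, and call their endpoints on $\partial\Lambda_r$ \emph{tips}. The number $n_r$ of tips is odd, and $\bbP(n_r\ge5)\lesssim(r/R)^{1+c_0}$ by Lemma~\ref{lem:annulus}. Let $r<R$ be the largest radius with $n_r\le3$. The probability that there is no such radius is $O(R^{-1-c_0})$, and the probability of a given value is $O((r/R)^{1+c_0})$. It therefore suffices to bound $|\av\chi|$ by $m(r)$, conditionally on $r$ and $\gamma=\gamma_r$.

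Call a hexagon of $\Lambda_R$ \emph{free} if its boundary contains no segment of $\gamma$. Let $\Omega'$ be the component of free hexagons that contains $\Lambda_r$. Each component of $\gamma$ starts along $\partial\Lambda_R$, so a loop in $\Gamma$ that contains no segment of $\gamma$ encloses only free hexagons. This has two consequences. First, $\Omega'$ has no holes, so it is a lattice domain. Second, a path in $\Gamma$ cannot leave $\Omega'$ and return without using $\gamma$. Thus, if we follow $\xi$ outward from a point where it enters $\Omega'$, we reach a tip before returning to $\Omega'$. Different entry points lead to different tips, so there are one or three entry points.

Condition also on the part of $\xi$ outside $\Omega'$, which determines $r$ and $\gamma$, and use (L2). Then $\chi$ becomes a twisted function of the pairing in $\Omega'$. With one entry point it vanishes. With three, planarity allows only three pairings in which no two $b$'s are paired, and they are cyclic shifts of each other. So $\chi=aZ_1$ with $|a|\le1$, and $a$ is the same for $b$ and for $-b$.
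\end{proof}

\subsection{A uniqueness lemma}

For distinct $\zeta_1,\zeta_2,\zeta_3\in\bbT$, let $\omega=1$ if they are in counterclockwise order and $\omega=-1$ otherwise.

\begin{lemma}\label{lem:unique}
Let $Y,Z_1,Z_2,Z_3$ be continuous functions on $\bbT^3$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $Y$ is symmetric, a permutation of the variables permutes the $Z_i$ accordingly, and $Z_{i+1}=\tau^{-\omega}Z_i$ on distinct triples.
\item For fixed $\zeta_2\ne\zeta_3$, the functions $Y+Z_1$ and $\omega\overline{Z_1}$ of $\zeta_1$ extend to elements of the disk algebra.
\item The function $Y_0(\zeta)=Y(\zeta,\zeta,\zeta)$ extends to an element of the disk algebra.
\end{enumerate}
Then $Z_1=0$.
\end{lemma}

\begin{proof}
By (c) we may subtract $\frac13\sum_iY_0(\zeta_i)$ from $Y$, and so assume $Y_0=0$. The hypotheses are preserved when we rotate all three variables by $e^{i\alpha}$ and average against $e^{-in\alpha}$. So we may also assume that the functions are homogeneous of some degree $n$ under such rotations.

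By (a), the function $Q=(\omega\overline{Z_1})^3$ is antisymmetric. By (b), it has no negative frequencies in $\zeta_1$, and hence none in any variable. Being homogeneous, it is a polynomial. It is therefore divisible by
\[
\Delta=(\zeta_1-\zeta_2)(\zeta_2-\zeta_3)(\zeta_3-\zeta_1),
\]
and so $\omega\overline{Z_1}=O(|\Delta|^{1/3})$. The same bound holds for its extension to $\zeta_1\in\bbD$.

Define $T_i=\overline{Z_i}/|\Delta|$. Then $T_1+T_2+T_3=0$ and $T_i=O(|\Delta|^{-2/3})$. On $\bbT^3$ we have $\Delta=-i\omega\zeta_1\zeta_2\zeta_3|\Delta|$, so that
\[
T_1=-i\,\zeta_1\zeta_2\zeta_3\,\frac{\omega\overline{Z_1}}{\Delta}.
\]
For fixed $\zeta_2\ne\zeta_3$, this function of $\zeta_1$ belongs to the Hardy space $H^1$ and vanishes at $0$. By (b), $\int_\bbT(Y+Z_1)T_1\,|d\zeta_1|=0$. The same holds for the other two indices.

Let $a_i$ be the distance between the two variables other than $\zeta_i$. Integrate the $i$th identity over $\{a_i>s\}$, where it converges absolutely, and sum over $i$:
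\begin{equation}\label{eq:energy}
\sum_i\int_{\{a_i>s\}}\frac{|Z_i|^2}{|\Delta|}=-\int_{\bbT^3}Y\sum_iT_i\one_{a_i>s}.
\end{equation}
The last sum vanishes unless $\min a_i\le s<\max a_i$. For $\rho\ge s$, the integral of $|\Delta|^{-2/3}$ over $\{\min a_i\le s,\ \max a_i>\rho\}$ is at most a constant times
\[
\int_0^sx^{-2/3}\,dx\int_\rho^\infty y^{-4/3}\,dy\lesssim(s/\rho)^{1/3}.
\]
Thus the right side of \eqref{eq:energy} is $O\bigl((s/\rho)^{1/3}+\sup_{\max a_i\le\rho}|Y|\bigr)$. Let $s\to0$ and then $\rho\to0$. Since $Y_0=0$, we get $\int|Z_1|^2/|\Delta|=0$.
\end{proof}

\subsection{Compactness}

\begin{proof}[Proof of Proposition~\ref{prop:twisted}]
By Lemma~\ref{lem:reduce}, it suffices to show that $r^{1+\eta}m(r)$ is bounded. Suppose that it is not. Let $R\to\infty$ along radii at which this quantity is larger than at all smaller radii. Lemma~\ref{lem:reduce} then gives
\begin{equation}\label{eq:growth}
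M(r)\lesssim(R/r)^{1+\eta}\,m(R),\qquad r\le R .
\end{equation}
Choose $\Omega_R\supset\Lambda_R$ and a boundary triple $\mathbf u$ with $|\av{Z_1}_{\mathbf u}|\ge m(R)/2$. The function $Z_1$ vanishes unless three strands run from $\Lambda_R$ to the boundary. So \eqref{eq:cond}, \eqref{eq:growth} and Lemma~\ref{lem:annulus} show that $\dist(0,\partial\Omega_R)\asymp R$.

Let $f_R:\cD\to\Omega_R$ be a Riemann map with $f_R(0)=0$. Along a subsequence, $f_R/R$ converges locally uniformly in $\bbD$ to a univalent function $f$. By \eqref{eq:beurling}, the preimages of the hexagons have diameters tending uniformly to $0$. For triples $\mathbf z=(z_1,z_2,z_3)$ of regular points, consider
\begin{equation}\label{eq:normalized}
\frac{\av Y_{\mathbf z}-\av Y_{\mathbf u}}{m(R)}\qquad\text{and}\qquad\frac{\av{Z_i}_{\mathbf z}}{m(R)}
\end{equation}
as functions of the points $\zeta_i=f_R^{-1}(z_i)$. We show that they have subsequential limits that contradict Lemma~\ref{lem:unique}.

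\smallskip\noindent\emph{Step 1: existence of limits.} Restrict the $\zeta_i$ to a compact subset of $\cD\setminus\{0\}$. Choose $r\asymp R$, with $r\le R/4$, so that the $z_i$ lie outside $\Lambda_{2r}$. Move $z_1$ along a path $\kappa\subset\Gamma\setminus\Lambda_r$. If $W$ is one of $Y,Z_1,Z_2,Z_3$, then by (L1) the value $\av W$ changes by $\av X$, where
\[
X=W(\xi\oplus\kappa)-W(\xi).
\]
This is a twisted function of the pairing inside $\Lambda_r$, even for $W=Y$: if two $b$'s are paired inside $\Lambda_r$, the two terms are equal. By \eqref{eq:cond} and \eqref{eq:growth}, the functions \eqref{eq:normalized} are bounded.

Moreover, $X=0$ unless the strands from at least two of the $b_j$ meet $\kappa$. If none does, the partners of the $b_j$ do not change. Suppose that only the strand from $b_1$ does. Then, both before and after the move, $b_2$ and $b_3$ are paired either with each other or with $z_2,z_3$ in a fixed order. This determines $W$.

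Now suppose that $\zeta_1$ moves within distance $\eps$ of a fixed point $\zeta\ne0$. For large $R$ we can choose $\kappa$ with $f_R^{-1}(\kappa)\subset B(\zeta,2\eps)$. We claim that $X$ vanishes off an event that is determined outside $\Lambda_r$ and has probability tending to $0$ with $\eps$, uniformly in large $R$.

For $\zeta\in\bbD$, apply Lemma~\ref{lem:annulus} to a wide annulus around $\kappa$ that avoids $z_2$ and $z_3$. For $\zeta\in\bbT$, note that $R/f_R$ is bounded and univalent on $\{|w|>1/2\}$. By the length--area inequality, there is $\rho\in(3\eps,\sqrt\eps)$ such that the image of $\cD\cap\{|w-\zeta|=\rho\}$ under $R/f_R$ has length at most $\eps_1=C(\log1/\eps)^{-1/2}$. The image $E$ of this arc under $f_R$ is a crosscut that separates $\kappa$ from $\Lambda_r$. Either $\diam E\lesssim\eps_1^{1/3}R$, or $E$ lies outside $B(0,\eps_1^{-1/3}R)$. Apply Lemma~\ref{lem:boundary} to the sets $E$ and $\Lambda_r$. In the first case we center it at an endpoint of $E$, and in the second at a boundary point nearest to $0$. This proves the claim.

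The same argument applies to $z_2$ and $z_3$. By \eqref{eq:cond} and the Arzel\`a--Ascoli argument, a subsequence of \eqref{eq:normalized} converges locally uniformly to continuous functions $Y^\infty,Z_i^\infty$ on $(\cD\setminus\{0\})^3$. By the choice of $\mathbf u$, we have $\max_{\bbT^3}|Z_1^\infty|\ge1/2$. Hypothesis (a) of Lemma~\ref{lem:unique} holds by symmetry and planarity.

\smallskip\noindent\emph{Step 2: holomorphicity.} Fix $z_2,z_3\in\partial\Omega_R$. Let $z_1$ run counterclockwise through the three edges at an interior vertex $x$. By (L4), the pairing changes only if there is a tripod at $x$. There are three types.
\begin{itemize}
\item The legs end at $b_j,z_2,z_3$. Then $Y=\tau^j$ and all $Z_i$ vanish, in each position of $z_1$.
\item The legs end at $b_1,b_2,b_3$. Extended to $v$, they are three disjoint paths from $x$ to $v$. Their order is clockwise at $v$, hence counterclockwise at $x$. So $Y$ takes the values $\tau,\tau^2,1$, and all $Z_i$ vanish.
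\item The legs end at two $b$'s and one $z$. Up to a cyclic shift of the $b$'s and an exchange of $z_2$ with $z_3$, they end at $b_1,b_2,z_2$, and $b_3$ is paired with $z_3$. Join $z_2$ to $z_3$ by an arc outside $\Omega_R$. We again get three disjoint paths from $x$ to $v$, so the counterclockwise order at $x$ is $b_1,b_2,z_2$. The three pairings are
\[
\{z_1b_1,\,z_2b_2,\,z_3b_3\},\qquad\{z_1b_2,\,z_2b_1,\,z_3b_3\},\qquad\{z_1z_2,\,b_1b_2,\,z_3b_3\}.
\]
So $Y+Z_1$ takes the values $\tau,\tau^2,1$, and $Z_2-Z_3$ takes the values $\tau^2-1,\ \tau-1,\ 0$.
\end{itemize}
In every case, the three values $h_1,h_2,h_3$ of $Y+Z_1$ satisfy $\sum_k\tau^kh_k=0$, and so do those of $\overline{Z_2-Z_3}$. The same relation then holds for $\av{Y+Z_1}$ and $\overline{\av{Z_2-Z_3}}$. It says that their discrete integrals vanish around the triangle formed by the centers of the three hexagons at $x$. By Morera's theorem, $Y^\infty+Z_1^\infty$ and $\overline{Z_2^\infty-Z_3^\infty}$ are holomorphic functions of $\zeta_1\in\bbD\setminus\{0\}$, for all $\zeta_2,\zeta_3\in\bbT$. This includes the case $z_2=z_3$, in which only the second type occurs.

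\smallskip\noindent\emph{Step 3: the singularity at $0$ is removable.} Keep $z_2,z_3$ on the boundary, and let $2r\le|z_1|\le4r$ with $r/R$ small. Let $\calE$ be the event that $\xi$ crosses $\Lambda_{R/2}\setminus\Lambda_{8r}$. There are four sources inside this annulus, so the number of crossings is even, and $\bbP(\calE)\lesssim(r/R)^{c_0}$. Off $\calE$ these four sources are paired among themselves, so all $Z_i$ vanish. Since $c_0=2\eta$, \eqref{eq:cond} and \eqref{eq:growth} give
\begin{equation}\label{eq:Zsmall}
|Z_i^\infty|\lesssim|\zeta_1|^{\eta-1}.
\end{equation}
Hence $\overline{Z_2^\infty-Z_3^\infty}$ has a removable singularity.

Let $h(z)$ be the value of $Y^\infty+Z_1^\infty$ at $\zeta_1=f^{-1}(z)$. As in Step 1, $\av{Y+Z_1}$ oscillates by $O(M(r))$ over $2r\le|z_1|\le4r$. So $h(z)=O(|z|^{-1-\eta})$, and $h$ has at most a simple pole at $0$.

To see that the residue vanishes, we use the symmetry built into $\av\cdot$. The variable $Y\one_{\calE^c}$ depends only on the restriction of $\xi$ to the interior edges of $\Lambda_{R/2}$. The law of this restriction depends only on the four sources inside. The map $z\mapsto-z$ exchanges the two terms of $\av\cdot$, so $\av{Y\one_{\calE^c}}$ takes the same value at $z_1$ and at $-z_1$. Move $z_1$ to $-z_1$ along a path $\kappa\subset\Lambda_{8r}\setminus\Lambda_r$; adding $\kappa$ does not affect $\calE$. Then $\av Y$ changes by $\av{X\one_\calE}=O(M(r)\bbP(\calE))$. Together with \eqref{eq:Zsmall}, this gives
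\[
h(z)-h(-z)=O(|z|^{\eta-1}).
\]
So $h$ has no pole.

On $\bbT^3$ we have $Z_2^\infty-Z_3^\infty=-i\sqrt3\,\omega Z_1^\infty$, so hypothesis (b) of Lemma~\ref{lem:unique} holds. If $z_2=z_3$, then $Z_1=0$ and $\av Y$ does not depend on $z_2$. Hence $Y^\infty(\zeta,\zeta,\zeta)=(Y^\infty+Z_1^\infty)(\zeta,1,1)$, and (c) holds as well. The lemma gives $Z_1^\infty=0$ on $\bbT^3$, which is a contradiction.
\end{proof}

\subsection{Summation by parts}

\begin{proof}[Proof of Lemma~\ref{lem:cauchy}]
For a branch point $v$, put
\[
d=1+\dist(v,\partial\Omega),\qquad p(v)=\mu(N(v,Cd)),\qquad o(v)=\osc(G;N(v,Cd)),
\]
where $C$ is a large constant. Let $S$ be the component of $v$ in the union of the hexagons of $\Omega$ that meet $B(v,d)$. By Lemma~\ref{lem:hitting}, the strands from $u_1,u_2,u_3$ all meet $S$ with probability at most $2p(v)$. If $d$ is large, a tripod at $v$ must in addition cross an annulus in $S$ with ratio of radii of order $d$. So Lemma~\ref{lem:KS}(a), (L2) and Lemma~\ref{lem:annulus} give, for every branch point,
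\begin{equation}\label{eq:psi1}
|\Psi(v)|\lesssim d^{-c_0}p(v).
\end{equation}

Suppose that $d$ is large, and let $v'$ be a neighbor of $v$. Choose the origin so that $v'=-v$, and take $z_i=u_i$. Deleting the segments $[v,b_j]$ identifies the tripods at $v$ with the configurations in which no two $b$'s are paired. If $u_1$ is joined to $b_k$, then $b_j$ is joined to $u_{1+k-j}$. Hence, if $n_1$ is the direction from $v$ to $b_1$,
\[
n_1\Psi(v)=\bbE_{b\cup U}[Z_1],\qquad-n_1\Psi(v')=\bbE_{(-b)\cup U}[Z_1].
\]
Apply \eqref{eq:cond} with $d/8<r\le d/4$, where $\calE$ is the event that the three strands meet $\Lambda_r$. By Proposition~\ref{prop:twisted},
\begin{equation}\label{eq:psi2}
|\Psi(v)-\Psi(v')|=|\av{Z_1}|\lesssim d^{-1-\eta}p(v).
\end{equation}

Let $dF$ denote the measure given by the jumps of $F$ along a counterclockwise contour. For a hexagon $H$ with center $c_H$ we have $\oint_{\partial H}dF=0$. So Lemma~\ref{lem:KS}(b) gives
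\[
-i\sqrt3\sum_j\tau^j\int G\,d\mu_j=\oint_{\partial\Omega}G\,dF-\sum_{H\subset\Omega}G(c_H)\oint_{\partial H}dF .
\]
Group the terms on the right by the point at which the jump occurs. At a boundary point, the jump along $\partial\Omega$ is the sum of the jumps along the adjacent hexagons of $\Omega$. At an interior vertex, the three jumps sum to zero. Hence a marked point $u_j$ contributes $O(\mu(\{u_j\})\osc(G;N(u_j,1)))$, and a branch point contributes $O(|\Psi(v)|\,o(v))$. We use this bound when $d$ is bounded.

We match the remaining vertices in pairs $v,v'$ along the edges of one fixed direction. The hexagons at $v$ have centers $v-n/\sqrt3$, where $n$ runs over the three edge directions at $v$. The corresponding jumps are $i\sqrt3\,n\Psi(v)$. Since $\sum n=\sum n^2=0$, Taylor's formula and Cauchy's estimates give
\[
\sum_nn\,G(v-n/\sqrt3)=\tfrac12n^3G''(v)+O(d^{-3}o(v)).
\]
The number $n^3$ is the same for the three edges at $v$, and it changes sign at $v'$. So the pair contributes at most a constant times
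\[
\bigl(d^{-2}|\Psi(v)-\Psi(v')|+d^{-3}|\Psi(v)|\bigr)\,o(v)\lesssim d^{-3-\eta}p(v)\,o(v),
\]
by \eqref{eq:psi1} and \eqref{eq:psi2}. The total over all branch points is therefore $O(\sum_vd^{-3-\eta}p(v)o(v))$.

For each $y\in\partial\Omega$, there are $O(4^k)$ vertices $v$ with $2^k\le d<2^{k+1}$ and $y\in N(v,Cd)$. For these vertices, $N(v,Cd)\subset N(y,2^{k+2}C)$. Writing $p(v)$ as an integral and exchanging it with the sum completes the proof.
\end{proof}

\section{Sharpness}\label{sec:sharp}

\begin{prop}\
\begin{enumerate}[label=(\alph*)]
\item There is a parallelogram $\Omega$, marked at its corners, such that $\limsup_{\delta\to0}\delta^{-1}|P(\Omega^\delta)-\Pi(\Omega)|>0$ when $\Omega^\delta$ consists of the hexagons with centers in $\Omega$.
\item There is a four-pointed disk with an admissible discretization for which $|P(\Omega^\delta)-\Pi(\Omega)|\ge\delta\log(1/\delta)$ for all small $\delta$.
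\item Every domain in Theorem~\ref{thm:smooth} with $\theta>\pi$ has an admissible discretization for which $|P(\Omega^\delta)-\Pi(\Omega)|\ge\delta^{\pi/\theta}$ for all small $\delta$.
\item There are lattice quadrilaterals $\Omega^\delta$, with interiors $\Omega$, for which $R$, $\Pi(\Omega)$ and $1-\Pi(\Omega)$ are of order one and $|P(\Omega^\delta)-\Pi(\Omega)|\gtrsim\delta^{1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $\Omega_a=\{x+ye^{i\pi/3}:0<x<a,\ 0<y<1\}$, and let the centers of the hexagons be $\delta(\mathbb Z+e^{i\pi/3}\mathbb Z)$ with $\delta=1/n$. By the Schwarz--Christoffel formula, $\Pi(\Omega_a)$ has derivative bounded away from zero on some interval of values of $a$. On the other hand, $\Omega_a^\delta$ is constant for $a\in(k/n,(k+1)/n)$. So for each large $n$ the error is at least $c/n$ on at least a third of that interval. A set of $a$ of positive measure therefore has this property for infinitely many $n$.

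(b) Take $\Omega=\bbD$, with marked points $w_1,w_2,w_3$ and $w_4=e^{i\pi/3}$. For a large constant $L$, put
\[
q(w)=\frac\pi2+i\log(1+\sqrt\delta-w/w_4),\qquad h(w)=we^{-L\delta q(w)}.
\]
Then $0<\Re q<\pi$, and $h'\to1$ uniformly on $\cD$ as $\delta\to0$. Define $w_j'\in\bbT$ by $\arg h(w_j')=\arg w_j$, and mark the domain $\Omega'=h(\bbD)$ at the points $h(w_j')$. Its sides are within $O(L\delta)$ of those of $\Omega$.

The difference $\arg w_j'-\arg w_j=L\delta\Im q(w_j')$ is $O(L\delta)$ for $j\le3$, and it equals $-(\frac12+o(1))L\delta\log(1/\delta)$ for $j=4$. Hence $|\Pi(\Omega')-\Pi(\Omega)|\ge cL\delta\log(1/\delta)$ for small $\delta$. Let $\Omega^\delta\subset\Omega'$ be a lattice quadrilateral with sides within $10\delta$ of those of $\Omega'$. Apply Theorem~\ref{thm:general} with $\ell=\lambda=\delta$ and with $\psi$ the normalized Riemann map of $\Omega'$. For small $\delta$ it gives $|P(\Omega^\delta)-\Pi(\Omega')|\le C\delta\log(1/\delta)$. Neither $c$ nor $C$ depends on $L$, so it suffices to take $L$ large.

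(c) A cyclic shift of the marked points replaces $P,\Pi$ by $1-P,1-\Pi$. So we may assume that the angle at $x_4$ is $\theta$. Let $p=\pi/\theta$, and move $x_4$ to a boundary point whose image $w_4'$ satisfies $|w_4'-w_4|=L\delta^p$. This changes $\Pi$ by at least $cL\delta^p$, and it moves $x_4$ by only $O(L^{1/p}\delta)$. Discretize the new quadrilateral by the largest component of the hexagons in $\Omega$, with marked points within $O(\delta)$ of the new ones. For fixed $L$ this is an admissible discretization of the original quadrilateral.

The proof of Theorem~\ref{thm:smooth} verifies (i)--(iii) for $w_4'$, with the same $\ell$ and with $K$ independent of $L$. On $B(w_4',L\delta^p/2)$ we have $\ell\asymp\delta^pL^{1-1/p}$, so this disk contributes $O(\delta^pL^{1-1/p}\log L)=O(\delta^p)$ to \eqref{eq:general}. Elsewhere $|w-w_4'|\ge|w-w_4|/3$, and the earlier estimate applies. Thus $|P(\Omega^\delta)-\Pi(w_4')|\le C\delta^p$ with $C$ independent of $L$, and again we take $L$ large.

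(d) From $\Lambda_1(0)$ remove a straight row of hexagons that runs from the boundary to the center. Put $u_1,u_2,u_3$ near fixed points of the circle, and put $u_4$ on an edge at the tip of the slit. This edge has harmonic measure of order $\delta^{1/2}$. So sliding $u_4$ along it changes $\Pi$ by an amount of that order, while it does not change $P$.
\end{proof}

\end{document}
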